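\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\usepackage[bookmarks=false]{hyperref}

\def\defn#1{{\sf #1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{The twist conjecture for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 20F55}
\keywords{Coxeter groups, isomorphism problem, twist conjecture}

\begin{document}

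\begin{abstract}
We prove that any two angle-compatible Coxeter generating sets of a finitely generated Coxeter group are related by elementary twists. Together with known reductions, this solves the isomorphism problem for Coxeter groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Coxeter group does not determine its Coxeter diagram. A general way of changing the diagram was described by Brady, McCammond, M\"uhlherr and Neumann \cite{BMMN}. Let $(W,S)$ be a Coxeter system, let $J\subseteq S$ be irreducible and spherical with longest element $w_J$, and let $J^\perp$ be the set of generators outside $J$ that commute with $J$. Suppose that $S\setminus(J\cup J^\perp)=A\sqcup B$ with $m_{ab}=\infty$ for all $a\in A$ and $b\in B$. Then
\[
A\cup J\cup J^\perp\cup w_JBw_J
\]
is again a Coxeter generating set of $W$, called an \defn{elementary twist} of $S$ along $J$. Two sets related by a sequence of elementary twists are \defn{twist-equivalent}. We allow $A=\emptyset$, so conjugate sets are twist-equivalent.

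Two Coxeter generating sets are \defn{angle-compatible} if every spherical subset with at most two elements of either set is conjugate to a subset of the other. This is an equivalence relation, and twist-equivalent sets are angle-compatible. M\"uhlherr's twist conjecture \cite{Muhlherr} asserts the converse. It is known for right-angled and skew-angled groups \cite{Muhlherr98,MW}, for $2$-spherical groups \cite{CM} and for chordal groups \cite{RT}. Caprace and Przytycki \cite{CP} proved it when there are no non-trivial twists, and Huang and Przytycki \cite{HP} treated groups of type FC in which only twists along small subsets occur.

We prove the conjecture for all Coxeter groups of finite rank.

\begin{theorem}\label{thm:main}
Let $S$ and $R$ be angle-compatible Coxeter generating sets of a finitely generated Coxeter group $W$. Then $S$ and $R$ are twist-equivalent.
\end{theorem}

Howlett--M\"uhlherr \cite{HM} and Marquis--M\"uhlherr \cite{MM} reduced the isomorphism problem to the angle-compatible case. The first of the following corollaries depends on these reductions, while the theorem and the second corollary do not.

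\begin{corollary}\label{cor:iso}
There is an algorithm that decides whether two finite Coxeter diagrams define isomorphic groups.
\end{corollary}

\begin{corollary}\label{cor:aut}
The automorphism group of a finitely generated Coxeter group is finitely generated.
\end{corollary}

Our starting point is the paper \cite{HW} of Hollenbach and Wegener. They determine the centralizer of a Coxeter element by reducing to maximal parabolic subgroups, which they control with the results of Deodhar and Krammer on conjugacy. Maximal parabolic subgroups are the pivot here too. We twist $S$ until $S\setminus\{x\}$ generates a parabolic subgroup with respect to $R$, for some generator $x$ with a label different from $2$ and $\infty$. We then replace $x$ by several right-angled generators and use induction. Besides \cite{Deodhar,Krammer}, the main inputs are the rigidity theorem of Caprace and M\"uhlherr \cite{CM}, the visual decompositions of Mihalik and Tschantz \cite{MT}, and the slide moves of Clay and Forester \cite{CF}.

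The paper is organized as follows. Section \ref{sec:cox} collects facts on parabolic subgroups, reflections and actions on trees. In Section \ref{sec:good} we study subsets of $S$ that generate a parabolic subgroup with respect to $R$. Section \ref{sec:right} deals with right-angled generators, and the proof is completed in Section \ref{sec:proof}. Section \ref{sec:artin} gives an outlook on Artin groups.

\section{Coxeter groups}\label{sec:cox}

\subsection{Generalities}
We refer to \cite{AB,Davis} for the standard facts in this subsection. Let $(W,S)$ be a Coxeter system of finite rank. We write $W_X=\langle X\rangle$.

Two distinct generators $s,t$ are \defn{adjacent} if $m_{st}<\infty$; note that this is not adjacency in the Coxeter diagram. We let $\lk(s)$ be the set of generators adjacent to $s$ and put $\st(s)=\lk(s)\cup\{s\}$. We call $s$ a \defn{cone point} if $\st(s)=S$. A subset is \defn{complete} if its elements are pairwise adjacent. A \defn{component} of $X\subseteq S$ always means an irreducible component. We write $X_\sph$ and $X_\infty$ for the unions of the spherical and of the non-spherical components of $X$. A generator $s$ is \defn{right-angled} if $m_{st}\in\{2,\infty\}$ for all $t\ne s$.

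\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Intersections of parabolic subgroups are parabolic. A parabolic subgroup contained in $W_I$ is conjugate in $W_I$ to a standard one. If $gW_Ig^{-1}=W_J$, then $g_0Ig_0^{-1}=J$ for some $g_0\in gW_I$. A spherical subset is maximal if and only if it generates a maximal finite subgroup.
\item\label{F2} For $x\in S\setminus I$, the centralizer of $x$ in $W_I$ is $W_{I\cap x^\perp}$.
\item\label{F3} A generator $s$ is right-angled if and only if its product with every other reflection has order $2$ or $\infty$. In that case its centralizer is $W_{\st(s)}$, and $s$ is not conjugate to another generator.
\end{enumerate}

From now on $S$ and $R$ are angle-compatible Coxeter generating sets of $W$. They have the same reflections and the same cardinality \cite[Section 3]{BMMN}. By \ref{F3}, twists do not change the number of generators that are not right-angled.

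All geometric notions refer to $R$. \defn{Points} are points of the Tits cone of $(W,R)$, and we identify chambers with elements of $W$. A \defn{residue} is a set of chambers $wW_I$ with $I\subseteq R$; its stabilizer is $wW_Iw^{-1}$. A set $Q$ is \defn{simple at} the chamber $w$ if $Q\subseteq wRw^{-1}$. The \defn{wall} of a reflection is its fixed set in the interior of the Tits cone. A reflection \defn{separates} two sets if they lie strictly on opposite sides of its hyperplane.

\begin{enumerate}[label=(F\arabic*),resume]
\item\label{F4} Only finitely many reflections separate two points. If none does, the points lie in a common closed chamber. Two residues that are not separated by a reflection intersect. If residues with stabilizers $G_1,G_2$ share a chamber $c$, then $\langle G_1,G_2\rangle c$ is a residue. Two walls intersect if and only if the product of their reflections has finite order.
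\end{enumerate}

\subsection{Conjugacy of parabolic subgroups and twists}

\begin{lemma}[{Deodhar \cite{Deodhar}, see \cite[Section 3.1]{Krammer}}]\label{lem:deodhar}
Let $I_0\subseteq S$ and $g\in W$ with $gI_0g^{-1}\subseteq S$. Then $g=w_{K_m}\cdots w_{K_1}$, where $I_i=w_{K_i}I_{i-1}w_{K_i}$ and $K_i$ is a spherical component of $I_{i-1}$ or of $I_{i-1}\cup\{t_i\}$ for some $t_i\in S$.
\end{lemma}

This is usually stated for elements that send simple roots to simple roots. A general $g$ differs from such an element by longest elements of spherical components of $I_0$.

We call $I\subseteq S$ \defn{isolated} if there is no $t\in S\setminus I$ whose component in $I\cup\{t\}$ is spherical. Equivalently, $I_\sph$ is a maximal spherical subset of $I_\infty^\perp$. Suppose that $gIg^{-1}\subseteq S$. By the lemma, if $I$ is isolated, then $g\in W_I$ and $gIg^{-1}=I$. If $I=I_\infty$, then $g\in W_{I^\perp}$.

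\begin{lemma}\label{lem:twist}
Let $S=A\sqcup B$, and let $E\subseteq A$ contain every element of $A$ that is adjacent to an element of $B$. If $g\in W_A$ and $gEg^{-1}\subseteq A$, then $A\cup gBg^{-1}$ is a Coxeter generating set twist-equivalent to $S$.
\end{lemma}

\begin{proof}
Suppose first that $g=w_K$, where $K\subseteq A$ is irreducible and spherical and $E\subseteq K\cup K^\perp$. Then $A\cup gBg^{-1}$ is the elementary twist along $K$ that conjugates $B\setminus K^\perp$. The hypothesis holds for the new set with $gEg^{-1}$ in place of $E$. The general case follows from Lemma \ref{lem:deodhar}, applied in $W_A$.
\end{proof}

\subsection{Supports of reflections}
Supports always refer to $S$. For a reflection $r$, let $\beta_r$ be its positive root in the natural representation of $(W,S)$, with simple roots $e_s$ and bilinear form $(\cdot,\cdot)$. The support $J=\supp(r)$ of $\beta_r$ is irreducible, and it is the smallest subset of $S$ with $r\in W_J$. We say that $y\in S$ \defn{raises} $r$ if $(\beta_r,e_y)<0$. In that case $\beta_{yry}$ has larger height than $\beta_r$, and its support is $J\cup\{y\}$. Every $y\notin J\cup J^\perp$ raises $r$.

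\begin{lemma}\label{lem:raise}
Let $\cH$ be a finite non-empty set of reflections with support $J$, and let $N\subseteq S$. Suppose that $yry\in\cH$ whenever $y\in N$ raises $r\in\cH$. Then $N\subseteq J\cup J^\perp$, and every component of $N$ that meets $J$ is spherical.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $K\subseteq J$ be a component of $N$, let $r\in\cH$ have maximal height, and let $\beta$ be the part of $\beta_r$ supported on $K$. Then $(\beta,e_y)\ge(\beta_r,e_y)\ge0$ for $y\in K$. Moreover $(\beta,e_y)>0$ for some $y\in K$. If $K\ne J$, this holds because $J$ is irreducible, and if $K=J$, it holds because $(\beta,\beta)=1$. As $\beta$ has positive coefficients on $K$, the form is positive definite on the span of the $e_y$ with $y\in K$ \cite[Theorem 3]{Vinberg}.
\end{proof}

\begin{lemma}\label{lem:allnone}
Let $J\subseteq S$ be irreducible, spherical and simple at the chamber $c$. Let $\mathcal P$ be a set of points such that each $j\in J$ fixes one of them. Suppose that $\mathcal P$ lies strictly on one side of each reflection with support $J$. Then either all or none of these reflections separate $c$ from $\mathcal P$.
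\end{lemma}

\begin{proof}
The roots $\alpha_j$, $j\in J$, that are positive on $c$ form a simple system for $W_J$. Each positive root $\gamma$ of full support has a well-defined sign on $\mathcal P$. Two such roots have the same sign if $\gamma'\in\mathbb R_{>0}\gamma+\mathbb R\alpha_j$, as one sees by evaluating at a point fixed by $j$. In particular, $\gamma$ has the same sign as the dominant root in its $W_J$-orbit.

There is only one orbit, except in types $B_n$, $F_4$ and $I_2(2k)$. In each of these types the two orbits contain roots $\gamma,\gamma'$ as above. In crystallographic notation we take $\varepsilon_1$ and $\varepsilon_1+\varepsilon_n$ in type $B_n$, and $1121$ and $1122$ in type $F_4$. In rank two any pair of roots of full support will do.
\end{proof}

\subsection{Actions on trees}
All actions on trees are without inversions. A \defn{visual decomposition} of $S$ \cite{MT} is a finite tree $\Lambda$ with \defn{vertex sets} $V_o\subseteq S$ such that
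\begin{itemize}
\item for each $s\in S$, the vertices $o$ with $s\in V_o$ form a non-empty subtree;
\item each adjacent pair lies in some $V_o$.
\end{itemize}
Then $W$ is the fundamental group of the tree of groups with vertex groups $W_{V_o}$ and edge groups $W_{V_o\cap V_{o'}}$. We call its Bass--Serre tree \defn{$S$-visual}. It is \defn{reduced} if no vertex set is contained in a neighboring one. This can be arranged by contracting edges, without changing the elliptic subgroups. If $y\in S$ is not a cone point, then $\cT_y$ denotes the reduced tree of the splitting
\[
W=W_{S\setminus\{y\}}*_{W_{\lk(y)}}W_{\st(y)}.
\]

\begin{lemma}\label{lem:helly}
Let $X\subseteq S$.
\begin{enumerate}[label=(\alph*)]
\item Let $Y\subseteq S\setminus X$ be complete, with all its elements adjacent to all elements of $X$. Then $W_{X\cup Y}$ is elliptic in every tree in which $W_X$ is elliptic.
\item Suppose that no generator outside $X$ is adjacent to all elements of $X$. Then $W_X$ fixes exactly one vertex of $\cT_y$ for each $y\notin X$. A subgroup that contains $W_X$ and is elliptic in all these trees equals $W_X$.
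\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the fixed subtrees of the elements of $X\cup Y$ intersect pairwise, so they have a common vertex. In (b) the set $X$ is isolated and not contained in $\lk(y)$. Hence $W_X$ is not conjugate into $W_{\lk(y)}$ and fixes no edge. An elliptic overgroup therefore lies in $\bigcap_{y\notin X}W_{S\setminus\{y\}}=W_X$.
\end{proof}

Let $e,e'$ be edges of a $W$-tree in different orbits, with a common vertex $o$, such that the stabilizer of $e$ fixes $e'$. The \defn{slide} of $e$ over $e'$ equivariantly detaches $e$ from $o$ and attaches it to the other end of $e'$.

\begin{theorem}[{Forester \cite{Forester}, Clay--Forester \cite{CF}}]\label{thm:slide}
Two reduced cocompact $W$-trees with the same elliptic subgroups are related by a finite sequence of slides through reduced trees.
\end{theorem}

For general groups two further moves are needed. Both require a loop in the quotient graph, which cannot occur here since $W$ is generated by involutions.

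The next result is a relative form of the decomposition matching theorem of Mihalik, Ratcliffe and Tschantz \cite{MRT}, in which we keep track of twists.

\begin{proposition}\label{prop:common}
Let $C\subseteq S$ be such that $W_C$ is parabolic with respect to $R$, and let $\cT$ be a $W$-tree in which $W_C$ is elliptic. Then there are a set $S_1$ twist-equivalent to $S$ and a reduced tree that is both $S_1$-visual and $R$-visual, with the following properties. Each vertex set in $S_1$ is conjugate to a subset of $S$ and fixes a vertex of $\cT$, and one of them contains a conjugate of $C$.
\end{proposition}

\begin{proof}
We argue as in \cite{MT}. Choose a finite subtree $\Lambda$ of $\cT$ that contains a vertex fixed by $C$, one fixed by each generator, and one fixed by each adjacent pair. The sets $V_o=\{s\in S\mid s\text{ fixes }o\}$, $o\in\Lambda$, form a visual decomposition. Its vertex groups are elliptic in $\cT$, and $W_C$ is elliptic in its tree.

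Since $W_C$ is also parabolic with respect to $R$, we can repeat this construction alternately for $R$ and $S$. The collection of elliptic subgroups decreases at each step, and there are only finitely many possibilities for it. We thus arrive at a reduced $S$-visual tree and a reduced $R$-visual tree with the same elliptic subgroups. These subgroups include $W_C$ and are elliptic in $\cT$. The vertex sets in $S$ have the required properties.

By Theorem \ref{thm:slide} it remains to realize a slide by twists that change each vertex set only by conjugation. Let $\Lambda$ be the fundamental domain of an $S$-visual tree, and slide $e$ over $e'$ at $o$. We may assume that $e'$ lies in $\Lambda$ and that $e=he_0$, with $e_0$ in $\Lambda$ and $h\in W_{V_o}$. Let $E,E'\subseteq S$ generate the stabilizers of $e_0,e'$. Multiplying $h$ by $W_{E'}$ on the left or by $W_E$ on the right does not change the slide. By \ref{F1} we may thus assume that $hEh^{-1}\subseteq E'$.

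Let $B$ be the set of generators outside $E$ that occur in the branch of $\Lambda$ beyond $e_0$. By Lemma \ref{lem:twist} we can replace $B$ by $hBh^{-1}$. The new tree is visual for the new generating set: the vertex sets of the branch are conjugated by $h$, and the branch is attached to the other end of $e'$.
\end{proof}

\section{Good subsets}\label{sec:good}

We call $X\subseteq S$ \defn{good} if $W_X$ is parabolic with respect to $R$. We say that $X$ is \defn{standardized} if $W_X=W_{X'}$ for some $X'\subseteq R$. By \ref{F1}, any chain of good subsets can be standardized by conjugating $R$.

Let $X$ be standardized. By \ref{F1}, the sets $X$ and $X'$ are angle-compatible Coxeter generating sets of $W_X$, so all our results apply inside $W_X$. The components of $X$ and of $X'$ generate the same subgroups, since these are determined by commutation of reflections. Furthermore
\begin{equation}\label{eq:perp}
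W_{X_\infty^\perp}=W_{(X'_\infty)^\perp},
\end{equation}
because by Lemma \ref{lem:deodhar} both sides equal the centralizer of $W_{X_\infty}$. Thus $X$ is isolated if and only if $X'$ is: both conditions say that $W_{X_\sph}$ is a maximal finite subgroup of \eqref{eq:perp}. In that case $W_{X'}$ is the only residue with stabilizer $W_X$.

\subsection{Complete subsets}

\begin{lemma}\label{lem:cone}
Let $C\subseteq S$ be good. Let $D\subseteq S\setminus C$ be maximal among the complete subsets whose elements are adjacent to all elements of $C$. Then $C\cup D$ is good. If $W_C=W_{C'}$ and $W_{C\cup D}=W_{C'\sqcup D'}$ with $C'\sqcup D'\subseteq R$, then each element of $D'$ is a cone point of $C'\cup D'$.
\end{lemma}

\begin{proof}
Let $P$ be the parabolic closure of $W_{C\cup D}$ with respect to $R$. After conjugating $R$, we can write $W_C=W_{C'}$ and $P=W_{C'\sqcup D'}$. Suppose that $y\in D'$ is not a cone point of $C'\cup D'$. By Lemma \ref{lem:helly}(a), the group $W_{C\cup D}$ is elliptic in the tree $\cT_y$ of $P$. It thus lies in a proper parabolic subgroup of $P$, a contradiction.

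So $D'$ consists of cone points, and $P$ is elliptic wherever $W_C$ is. Lemma \ref{lem:helly}(b) for $X=C\cup D$ gives $P=W_{C\cup D}$.
\end{proof}

The theorem of Caprace and M\"uhlherr \cite{CM} says the following. If a Coxeter generating set is irreducible, complete and not spherical, then every Coxeter generating set consisting of its reflections is conjugate to it. We record a known consequence.

\begin{lemma}\label{lem:complete}
Every maximal complete subset of $S$ is conjugate to a maximal complete subset of $R$.
\end{lemma}

\begin{proof}
Let $Q$ be such a subset. By Lemma \ref{lem:cone} with $C=\emptyset$ we may assume that $W_Q=W_{Q'}$ with $Q'\subseteq R$ complete. The set $Q'$ is maximal by Lemma \ref{lem:helly}. Corresponding non-spherical components of $Q$ and $Q'$ are conjugate in the group they generate, by \cite{CM}.

Let $K$ be a spherical component of $Q$. By angle-compatibility, the roots of $s,t\in K$ in the natural representation of $(W,R)$ have inner product $\pm\cos(\pi/m_{st})$. The diagram of $K$ is a tree, so we can choose the roots such that all these signs are negative. They then form a simple system, and $K$ is conjugate in $W_K$ to the corresponding component of $Q'$.
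\end{proof}

\subsection{Adding a generator}

\begin{proposition}\label{prop:rigid}
Let $S=C\sqcup D$, where $C$ is standardized and $D\ne\emptyset$ consists of cone points. Suppose that $C$ is isolated or that $|D|=1$. Then every complete subset of $S$ is conjugate to a subset of $R$ by an element of $W_C$.
\end{proposition}

\begin{proof}
Write $R=C'\sqcup D'$ with $W_C=W_{C'}$. By Lemma \ref{lem:cone}, $D'$ consists of cone points. Let $\omega$ be a point of the closed fundamental chamber with stabilizer $W_C$. The closed chambers containing $\omega$ are the elements of $W_C$.

In this proof $Q$ denotes a maximal complete subset of $S$, so $D\subseteq Q$. Choose a chamber $c_Q$ at which $Q$ is simple. If $J$ is a spherical component of $Q$, we are free to replace $c_Q$ by $w_Jc_Q$. We may therefore assume:
\begin{equation}\label{eq:choice}
\text{for each such $J$, some reflection with support $J$ does not separate $\omega$ from $c_Q$.}
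\end{equation}
We have to show that no reflection separates $\omega$ from any $c_Q$.

\smallskip
\emph{Step 1. A reflection that separates $\omega$ from $c_Q$ lies in $W_Q$.}
Put $Q'=c_Q^{-1}Qc_Q\subseteq R$ and let $y\in R\setminus Q'$. Then $y$ is not adjacent to some element of $Q'$, and both lie in $C'$. Hence $W_C$ is not elliptic in $\cT_y$. The $W_C$-translates of the base edge of $\cT_y$ form a subtree $\cT_C$, and each $a\in C$ fixes a vertex of $\cT_C$.

The subtree $\Fix(W_D)$ meets $\Fix(a)$ for each $a\in C$. It also meets $\cT_C$, since otherwise all $a\in C$ would fix the vertex of $\cT_C$ nearest to it. So $\cT_C$, $\Fix(W_D)$ and the $\Fix(a)$ with $a\in Q\cap C$ intersect pairwise, and $W_Q$ fixes a vertex of $\cT_C$. By Lemma \ref{lem:helly}(b) this vertex is $c_QW_{R\setminus\{y\}}$. Thus $c_Q\in W_{C'}W_{R\setminus\{y\}}$, and the shortest element of $W_{C'}c_Q$ lies in $W_{R\setminus\{y\}}$.

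As $y$ was arbitrary, this shortest element lies in $W_{Q'}$. So the residue $c_QW_{Q'}$, whose stabilizer is $W_Q$, contains a chamber of $W_C$. The claim follows.

\smallskip
Suppose now that some reflection separates $\omega$ from some $c_Q$. Choose the reflection and $Q$ such that the support $J$ is maximal. Then $J\subseteq Q$ and $J\not\subseteq C$. Let $\cH$ be the set of reflections with support $J$ that separate $\omega$ from $c_Q$. We will use the following observation.
\begin{itemize}
\item[$(\ast)$] Let $r\ne y$ be a reflection that separates two objects, each of which is a point fixed by $y$ or a chamber at which $y$ is simple. Then $yry$ separates them too.
\end{itemize}

\emph{Step 2. There is some $y\in C\setminus(J\cup J^\perp)$.}
Suppose not. Let $\alpha_j$, $j\in J$, be the roots that are positive on $c_Q$. Then $\omega(\alpha_t)<0$ for some $t\in J$, and necessarily $t\in D$. The component $K$ of $t$ in $C\cup\{t\}$ lies in $J$. Each reflection of $W_K$ with $t$ in its support separates $\omega$ from $c_Q$. There are only finitely many of these, so $K$ is spherical. Hence $C$ is not isolated and $D=\{t\}$. But then $K=J$ is a spherical component of $Q$ that violates \eqref{eq:choice}.

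\smallskip
\emph{Step 3.} Let $\hat Q$ be a maximal complete subset containing the generator $y$ of Step 2. By $(\ast)$ and the maximality of $J$, no reflection with support $J$ separates $\omega$ from $c_{\hat Q}$. So $\cH$ is also the set of reflections with support $J$ that separate $c_Q$ from $c_{\hat Q}$.

Suppose that $z\in Q$ raises $r\in\cH$. If $z\in C$, then $zrz$ separates $\omega$ from $c_Q$ by $(\ast)$. If $z\in D$, then $zrz$ separates $c_Q$ from $c_{\hat Q}$. It does not fix $\omega$, so it separates $\omega$ from one of these chambers. In both cases the maximality of $J$ gives $\supp(zrz)=J$, and $zrz\in\cH$. By Lemma \ref{lem:raise}, $J$ is a spherical component of $Q$.

If $|J|=1$, this contradicts \eqref{eq:choice}. Otherwise let $\mathcal P$ consist of $\omega$ and, for each $d\in J\cap D$, a point in the open face of $c_{\hat Q}$ fixed by $d$. Lemma \ref{lem:allnone} shows that all reflections with support $J$ lie in $\cH$. This again contradicts \eqref{eq:choice}.
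\end{proof}

\begin{corollary}\label{cor:corank}
Let $x\in S$ and suppose that $U=S\setminus\{x\}$ is standardized. Then every complete subset of $S$ is conjugate to a subset of $R$ by an element of $W_U$.
\end{corollary}

\begin{proof}
For subsets of $U$ we use Lemma \ref{lem:complete} in $W_U$. If $x$ is a cone point, Proposition \ref{prop:rigid} applies. Assume that it is not, and write $R=U'\cup\{x'\}$ with $W_U=W_{U'}$. By Lemma \ref{lem:helly}(a), $x'$ is not a cone point either, $W_{\st(x)}$ is elliptic in $\cT_{x'}$, and $W_{\st(x')}$ is elliptic in $\cT_x$.

The two trees thus have the same elliptic subgroups. They admit no slides, so they coincide by Theorem \ref{thm:slide}. After conjugating $R$ by an element of $W_U$, both $\st(x)$ and $\lk(x)$ are standardized. Now apply Proposition \ref{prop:rigid} in $W_{\st(x)}$.
\end{proof}

\begin{corollary}\label{cor:add}
Let $E\subseteq S$ be standardized, and suppose that some generator outside $E$ is adjacent to all elements of $E$. Then there are $g\in W$ and $t\in S$ such that $gEg^{-1}\subseteq S\setminus\{t\}$ and $g^{-1}tg$ is conjugate to an element of $R$ by an element of $W_E$.
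\end{corollary}

\begin{proof}
Write $W_E=W_{E'}$ with $E'\subseteq R$. Suppose first that $E$ is isolated, and choose $D\ne\emptyset$ as in Lemma \ref{lem:cone}. A residue with stabilizer $W_{E\cup D}$ contains a residue with stabilizer $W_E$, which can only be $W_{E'}$. So $E\cup D$ is standardized. By Proposition \ref{prop:rigid} in $W_{E\cup D}$ we can take $g=1$ and any $t\in D$.

If $E$ is not isolated, there is $t'\in(E'_\infty)^\perp\setminus E'$ such that $E'_\sph\cup\{t'\}$ is spherical. By Lemma \ref{lem:complete} we may conjugate $R$ by an element of $W_{E_\sph}$ so that $E'_\sph=E_\sph$. The same lemma gives an element $g$ of the group \eqref{eq:perp} that conjugates $E_\sph\cup\{t'\}$ into $E_\infty^\perp$. Take $t=gt'g^{-1}$.
\end{proof}

\section{Right-angled generators}\label{sec:right}

\subsection{Folding}
For $U=\emptyset$ the following lemma is the known right-angled case of the conjecture \cite{Muhlherr98}. The proof is the usual folding argument.

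\begin{lemma}\label{lem:fold}
Let $S=U\sqcup F$, where $U$ is standardized and all elements of $F$ are right-angled. After twists that fix $U$ pointwise, each $f\in F$ is conjugate to an element of $R$ by an element of $W_U$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the residue $W_U$. For a reflection $r$, let $\delta(r)$ be the minimal length of a gallery from $\Omega$ to a chamber at which $r$ is simple. The function $\delta$ is invariant under conjugation by $W_U$. Put $\mathcal G=\{gfg^{-1}\mid g\in W_U,\ f\in F\}$. By \ref{F3}, no element of $\mathcal G$ lies in $W_U$.

Suppose that some $r=gf_0g^{-1}\in\mathcal G$ separates $\Omega$ from the wall of an element of $\mathcal G$. After conjugating by $W_U$, the set $B$ of those $f\in F$ whose wall is separated from $\Omega$ by $r$ is non-empty. For $f\in B$, a minimal gallery from $\Omega$ to the wall of $f$ crosses the wall of $r$. Hence $\delta(r)<\delta(f)$ and $\delta(rfr)<\delta(f)$. As $\delta(r)=\delta(f_0)$, we have $f_0\notin B$, and so $r\in W_{S\setminus B}$.

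Let $s\in S\setminus B$ be adjacent to an element of $B$. Its wall has a point beyond the wall of $r$. It does not lie entirely there, because $s\notin B$ and because the walls of $U$ pass through $\Omega$. So the two walls meet, and $s$ commutes with $r$ by \ref{F3}. By Lemma \ref{lem:twist} we can replace $B$ by $rBr$, and this decreases $\sum_{f\in F}\delta(f)$.

We may therefore assume that no such $r$ exists. Then the positive roots of any two distinct elements of $\mathcal G$ have inner product $0$ or at most $-1$. By \cite[Theorem 4.4]{Dyer}, $\mathcal G$ is the canonical generating set of the normal subgroup $\langle\mathcal G\rangle$. In particular it contains $R\cap\langle\mathcal G\rangle$. Each $f\in F$ is conjugate to some $f'\in R$, and so $f'\in\mathcal G$. By \ref{F3}, $f'=gfg^{-1}$ for some $g\in W_U$.
\end{proof}

\begin{lemma}\label{lem:core}
Let $S=U\sqcup F$ and $U=C\sqcup\{x\}$, where $C$ and $U$ are good and $F\ne\emptyset$ consists of right-angled generators. After twists that fix $U$ pointwise, $C\cup\{f\}$ is good for some $f\in F$.
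\end{lemma}

\begin{proof}
Standardize $C$ and $U$, write $W_U=W_{U'}$, and apply Lemma \ref{lem:fold}. From now on we work in the Tits cone of $(W_U,U')$, and orthogonal sets are taken in $U$ or $U'$. Let $\Omega$ be the residue $W_C$, and let $\omega$ be a point of the closed fundamental chamber with stabilizer $W_C$. By Corollary \ref{cor:corank}, each complete subset of $U$ is simple at a chamber of $\Omega$.

For $f\in F$ put $\cR_f=\{g\in W_U\mid g^{-1}fg\in R\}$. By \ref{F2} this is a residue with stabilizer $W_{U\cap\lk(f)}$. Choose a point $p_f$ with the same stabilizer in the corresponding face.

If $f_1,f_2\in F$ are adjacent, then $\cR_{f_1}\cap\cR_{f_2}\ne\emptyset$. Indeed, a reflection of $W_U$ separating these residues would commute with neither $f_i$. By \ref{F3} it would separate the walls of $f_1$ and $f_2$ in the Tits cone of $W$, but these walls meet.

Fix a maximal subset $F_0\subseteq F$ that is connected under adjacency, and let $N\subseteq U$ be the set of generators adjacent to an element of $F_0$. By \ref{F4} the residues $\cR_f$, $f\in F_0$, lie in a residue $\cR$ with stabilizer $W_N$. If $g\in W_U$ and $gNg^{-1}\subseteq U$, then Lemma \ref{lem:twist} allows us to replace $F_0$ by $gF_0g^{-1}$. We call this a \emph{move}. It translates $\cR$ and the points $p_f$, $f\in F_0$, by $g$.

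If some $\cR_f$ meets $\Omega$, then $C\cup\{f\}$ is good. Suppose that this happens for no $f\in F_0$ after any sequence of moves.

\smallskip
\emph{Step 1.} Each $p_f$ with $f\in F_0$ is separated from $\omega$ by some reflection. All such reflections have $x$ in their support. Let $J$ be maximal among these supports, and let $\cH$ be the set of such reflections with support $J$.

No $p_f$ with $f\in F_0$ is fixed by $W_J$. Otherwise, take a reflection $r$ separating it from $\omega$. Then $\supp(r)\not\subseteq J$. The elements of $J\setminus\{x\}$ fix both points. As $J$ is irreducible and $x\in\supp(r)$, we can raise $r$ repeatedly by these elements until its support contains $J$. This contradicts the maximality of $J$.

It follows that no reflection with support $J$ fixes one of these points. Points of adjacent generators lie in a common closed chamber. So the points $p_f$, $f\in F_0$, lie strictly on one side of each reflection with support $J$.

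Let $y\in N$ raise $r\in\cH$, and choose $f\in F_0$ such that $y$ fixes $p_f$. If $y\in C$, then $yry$ separates $\omega$ from $p_f$. If $y=x$, we get the same conclusion by applying observation $(\ast)$ from the proof of Proposition \ref{prop:rigid} to a chamber of $\Omega$ at which $x$ is simple. So $yry\in\cH$ by the maximality of $J$. Lemma \ref{lem:raise} yields
\begin{equation}\label{eq:N}
N\subseteq J\cup J^\perp\qquad\text{and}\qquad N_\infty\subseteq J^\perp\subseteq C.
\end{equation}

\emph{Step 2. After a move, $\cR$ meets $\Omega$.}
The set $N_\infty$ is good. Choosing a suitable chamber of $\Omega$ as the fundamental one, we have $W_{N_\infty}=W_M$ with $M\subseteq U'$. Put $G=W_{N_\infty^\perp}=W_{M^\perp}$. By \ref{F1} and Lemma \ref{lem:deodhar} we can write $\cR=hW_{M\cup I}$, where $h\in G$, the set $I\subseteq M^\perp$ is spherical, and $hW_Ih^{-1}=W_{N_\sph}$.

By \eqref{eq:N} we have $x\in N_\infty^\perp$. So $G\cap W_C$ is a standard parabolic subgroup of corank one in $G$ for both generating sets. Corollary \ref{cor:corank}, with the roles of the two sets exchanged, gives $k\in G\cap W_C$ with $kIk^{-1}\subseteq N_\infty^\perp$. By \ref{F1} there is $g\in kh^{-1}W_{N_\sph}$ with $gN_\sph g^{-1}=kIk^{-1}$. This element centralizes $N_\infty$, so it defines a move, and $k\in g\cR\cap\Omega$.

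\smallskip
\emph{Step 3.} Assume that $\cR$ meets $\Omega$, and repeat Step 1. An element of $\cH$ now separates two chambers of $\cR$, so $J\subseteq N$. By \eqref{eq:N}, $J$ is the component of $x$ in $N$, and it is spherical. It is simple at a chamber of $\Omega$. By Lemma \ref{lem:allnone}, every reflection with support $J$ separates $\omega$ from all $p_f$ with $f\in F_0$.

Now apply the move $g=w_J$. It changes neither $N$ nor $\cR$, and afterwards no reflection with support $J$ separates $\omega$ from these points. But the argument just given applies again and produces such a reflection. This contradiction proves the lemma.
\end{proof}

\subsection{Making a generator right-angled}
Let $n(S)$ be the number of generators in $S$ that are not right-angled.

\begin{proposition}\label{prop:convert}
Suppose that $x\in S$ is not right-angled and that $U=S\setminus\{x\}$ is good. Assume that Theorem \ref{thm:main} holds for all Coxeter generating sets $\tilde S$, of any finite rank, with $n(\tilde S)<n(S)$. Then $S$ is twist-equivalent to $R$.
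\end{proposition}

\begin{proof}
By Corollary \ref{cor:corank} we may assume that $R=U'\cup\{x\}$ and $W_U=W_{U'}$. Let $Z$ be the centralizer of $x$ in $W_U$. By \ref{F2} it is generated by $U\cap x^\perp$, and also by $U'\cap x^\perp$. Put $L=\{a\in U\mid 3\le m_{xa}<\infty\}$. For $a\in L$, Corollary \ref{cor:corank} gives $z_a\in W_U$ with $z_a^{-1}\{x,a\}z_a\subseteq R$. As $x$ is the only element of $R$ outside $W_U$, we have $z_a\in Z$.

Let $\tilde W$ be obtained from $W_U$ by adjoining involutions $\tilde x$ and $f_a$, $a\in L$, subject to
\[
[\tilde x,Z]=1,\qquad [f_a,\tilde x]=[f_a,a]=1.
\]
The element $z_a^{-1}f_az_a$ commutes with $\tilde x$ and with $z_a^{-1}az_a\in U'$. Rewriting the presentation shows that
\[
\tilde S=U\cup\{\tilde x\}\cup\{f_a\mid a\in L\}
\qquad\text{and}\qquad
\tilde R=U'\cup\{\tilde x\}\cup\{z_a^{-1}f_az_a\mid a\in L\}
\]
are both Coxeter generating sets of $\tilde W$. They are angle-compatible. Indeed, $U$ and $U'$ are angle-compatible in $W_U$, their subsets generating $Z$ have the same reflections, and the pairs containing $f_a$ are matched by $z_a$. The new generators are right-angled, so $n(\tilde S)<n(S)$. Hence there is a sequence of elementary twists $\tilde S=\tilde S_0,\dots,\tilde S_m=\tilde R$. We transfer it to $W$.

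Let $\rho\colon\tilde W\to W_U$ be the retraction that kills the new generators. For reflections conjugate to an element of $U$ or to $\tilde x$ we define
\[
\lambda(gug^{-1})=\rho(g)u\rho(g)^{-1}\quad(u\in U),\qquad
\lambda(g\tilde xg^{-1})=\rho(g)x\rho(g)^{-1}.
\]
This is well defined, since $\rho$ maps the centralizer of $\tilde x$ to $Z$ by \ref{F3}. Write $\tilde S_i=U_i\sqcup\{\tilde x_i\}\sqcup F_i$ according to conjugacy classes. We claim that for every $i$:
\begin{enumerate}[label=(\roman*)]
\item $\lambda$ maps $U_i\cup\{\tilde x_i\}$ bijectively onto a Coxeter generating set $S_i$ of $W$ that is twist-equivalent to $S$;
\item $\lambda$ preserves the labels within $U_i$, and $u\in U_i$ commutes with $\tilde x_i$ if and only if $\lambda(u)$ commutes with $\lambda(\tilde x_i)$;
\item if $u\in U_i$ and $\lambda(u)\lambda(\tilde x_i)$ has finite order at least $3$, then some $f\in F_i$ satisfies $\lk(f)=\{\tilde x_i,u\}$.
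\end{enumerate}
This holds for $i=0$. Consider the next twist, along $J$ and with partition $A\sqcup B$. If $J\not\subseteq U_i$, then $J$ is a single right-angled generator and $\rho(w_J)=1$. Neither the diagram nor the images under $\lambda$ change.

Let $J\subseteq U_i$. Then $\rho(w_J)=w_{\lambda(J)}$, and $\lambda$ respects $J^\perp$ by (ii). Consider a triple $\{\tilde x_i,f,u\}$ as in (iii). If $f\in J^\perp$, then $J=\{u\}$. Otherwise $f$ lies in $A$ or $B$, and it is adjacent to the other two elements. In both cases the triple does not meet both $A$ and $B$. Therefore no element of $\lambda(A\setminus F_i)$ is adjacent to an element of $\lambda(B\setminus F_i)$, and $S_{i+1}$ is the elementary twist of $S_i$ along $\lambda(J)$ for this partition.

The two twists change labels in the same way. Each triple is replaced by a triple of the new generating set, which is either the same one or its conjugate by $w_J$. So (i)--(iii) hold for $i+1$. Finally, $S_m=\lambda(U'\cup\{\tilde x\})=R$.
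\end{proof}

\section{The proof}\label{sec:proof}

It remains to produce a generator as in Proposition \ref{prop:convert}.

\begin{proposition}\label{prop:corank}
Suppose that $n(S)>0$. After twisting $S$, there is a generator $x\in S$ that is not right-angled and for which $S\setminus\{x\}$ is good.
\end{proposition}

\begin{proof}
We let $S$ vary in its twist class. Let $k$ be the largest size of a good subset that omits a generator which is not right-angled. The empty set is such a subset, so $k$ exists. A good subset with more than $k$ elements contains all generators that are not right-angled.

A \emph{configuration} is a triple $(S,C,V)$ with $C,V\subseteq S$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|C|=k$, and $C$ omits a generator that is not right-angled;
\item $C$ and $V$ are standardized for one and the same conjugate of $R$;
\item $C\cup V$ contains all generators that are not right-angled;
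\item every path of adjacent generators from $C\setminus V$ to $V\setminus C$ meets $E=C\cap V$.
\end{enumerate}
Configurations exist, since we can take $V=S$. The \emph{weight} of a subset of $S$ is the number of its elements that lie in $C$ or are not right-angled. Choose a configuration in which $V$ has minimal weight. Let $x\in V\setminus C$ be a generator that is not right-angled.

\smallskip
\emph{Step 1. The generator $x$ is adjacent to all elements of $E$.}
Suppose not. By (c) and (d), each element of $\st(x)$ that contributes to its weight lies in $V$. As $\st(x)$ misses an element of $E$, its weight is smaller than that of $V$.

The group $W_C$ is elliptic in $\cT_x$. Apply Proposition \ref{prop:common} to $\cT_x$. We obtain a twisted set $S_1$ and a vertex set $V_0\subseteq S_1$ that contains a conjugate $C_1$ of $C$. If $V_0\ne C_1$, put $V_1=V_0$. Otherwise let $V_1$ be a neighboring vertex set; there is one because $W$ is not elliptic in $\cT_x$.

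The tree is also $R$-visual, so (b) holds for $(S_1,C_1,V_1)$. In particular $C_1\cup V_1$ is good. It has more than $k$ elements, which gives (c). Conditions (a) and (d) are clear, so $(S_1,C_1,V_1)$ is a configuration.

Let $Q\subseteq S$ be maximal among the complete subsets that contain $x$ and no right-angled generator. By Lemma \ref{lem:deodhar}, $Q$ is not conjugate to any other subset of $S$. Indeed, a step that changed $Q$ would use a generator $t\notin Q$ that is adjacent to all of $Q$ and not right-angled. So $W_Q$ is not conjugate into $W_{S\setminus\{x\}}$, and in particular not into $W_{C_1}$.

On the other hand, $Q$ is conjugate to a complete subset of $S_1$. By (c) and (d) this subset lies in $C_1$ or in $V_1$, hence in $V_1$. So $W_{V_1}$ is not conjugate into $W_{S\setminus\{x\}}$. Being elliptic in $\cT_x$, it is conjugate into $W_{\st(x)}$. Since $V_1$ is conjugate to a subset of $S$, it is conjugate to a subset of $\st(x)$ by \ref{F1}. By \ref{F3}, this conjugation sends the right-angled elements of $V_1\cap C_1$ to elements of $C$. Thus the weight of $V_1$ is at most that of $\st(x)$, contrary to the choice of $V$.

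\smallskip
\emph{Step 2.} Standardize $C$ and $V$ simultaneously. Then $E$ is standardized too. By Step 1 we can apply Corollary \ref{cor:add} in $W_V$. We get $g\in W_V$ and $t\in V$ such that $gEg^{-1}\subseteq V\setminus\{t\}$ and $g^{-1}tg$ is conjugate to an element of $R$ by an element of $W_E$.

Let $B$ be the set of generators that can be reached from $C\setminus E$ by a path of adjacent generators avoiding $E$. By (d) it is disjoint from $V$. Replace $B$ by $gBg^{-1}$, using Lemma \ref{lem:twist}. The new generating set contains the disjoint union of $C_2=gCg^{-1}$ and $\{t\}$. This union is good, because $\langle C,g^{-1}tg\rangle$ is a standard parabolic subgroup with respect to $R$.

The set $C_2\cup\{t\}$ has $k+1$ elements, so it contains all generators that are not right-angled. The set $C_2$ contains only as many of them as $C$, so $t$ is not right-angled. If there were further generators, Lemma \ref{lem:core} would give, after twisting, a good subset $C_2\cup\{f\}$ omitting $t$. This contradicts the definition of $k$. Hence $C_2\cup\{t\}$ is the whole generating set, and $t$ is the required generator.
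\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
We use induction on $n(S)$. If $n(S)=0$, then Lemma \ref{lem:fold} with $U=\emptyset$ shows that $S$ can be twisted to a subset of $R$, that is, to $R$. If $n(S)>0$, we apply Proposition \ref{prop:corank} and then Proposition \ref{prop:convert}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
By \cite{HM,MM} (see also \cite{Muhlherr} and the introduction of \cite{CP}), it suffices to decide whether two given diagrams belong to angle-compatible Coxeter generating sets of one group. By Theorem \ref{thm:main} this is the case if and only if the diagrams are related by elementary twists. The effect of an elementary twist can be read off from the diagram, and it changes neither the rank nor the set of labels. So the twist class of a diagram is finite and can be listed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
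Fix a Coxeter generating set $R$ of $W$. Let $\mathcal X$ be the graph whose vertices are the Coxeter generating sets angle-compatible with $R$, and whose edges are the elementary twists. It is locally finite, and it is connected by Theorem \ref{thm:main}.

The automorphisms that send $R$ to a vertex of $\mathcal X$ form a subgroup $G$ of $\Aut(W)$. It acts on $\mathcal X$ with finite vertex stabilizers. There are finitely many orbits of vertices, since two vertices with the same diagram lie in the same orbit. Hence $G$ is finitely generated.

Finally, $W$ has only finitely many conjugacy classes of subsets that generate a finite subgroup. The group $G$ contains the kernel of the action of $\Aut(W)$ on these classes, so it has finite index.
\end{proof}

\section{Outlook: Artin groups}\label{sec:artin}

Let $A(W,S)$ denote the Artin group of $(W,S)$. An elementary twist of the diagram does not change the isomorphism type of the Artin group \cite{BMMN}. Theorem \ref{thm:main} therefore has the following consequence.

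\begin{corollary}
If $S$ and $R$ are angle-compatible Coxeter generating sets of a finitely generated Coxeter group $W$, then $A(W,S)\cong A(W,R)$.
\end{corollary}

The twist conjecture for Artin groups predicts that two diagrams with isomorphic Artin groups are twist-equivalent. By Theorem \ref{thm:main}, it is equivalent to a positive answer to the following question.

\begin{question}
Suppose that $A(W_1,S_1)\cong A(W_2,S_2)$. Is there an isomorphism $W_1\to W_2$ that sends $S_1$ to a set angle-compatible with $S_2$?
\end{question}

\end{document}
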